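\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\eps{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\id}{\mathrm{id}}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\sgn}{sgn}
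\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Growth of Sobolev norms for perturbations of BO]{Polynomial growth of Sobolev norms for conservative perturbations of the Benjamin--Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large $s$, we prove that an arbitrarily small skew-adjoint Fourier multiplier of order zero can make a small solution of the periodic Benjamin--Ono equation grow in $H^s(\T)$ like a power of $t$, along a sequence of times. The perturbed equation is autonomous and Hamiltonian, and the growing solution is almost periodic in $H^3(\T)$. Such growth also occurs for arbitrarily small perturbations of the intermediate long wave equation, at any depth, and of the Smith equation.

The energy is carried by long chains of five-wave resonances. To control the solution for all time, we use a KAM scheme whose smallness condition does not depend on the dimension of the torus.
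\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Long internal waves in a fluid of great depth are described by the Benjamin--Ono equation \cite{Benjamin,Ono}
\begin{equation}\tag{BO}\label{BO}
\partial_t u=H\partial_x^2u-2u\partial_xu,
\end{equation}
where $H$ is the Fourier multiplier with symbol $-i\sgn(n)$. We consider real-valued solutions on $\T=\R/2\pi\Z$.

This equation is completely integrable, and its energy cannot escape to high frequencies. Indeed, for $s>-\frac12$, every solution in $H^s(\T)$ is almost periodic in time with values in that space \cite{GK,GKT}. We will show that this is no longer true after an arbitrarily small linear perturbation of order zero, even one that preserves the Hamiltonian structure.

\subsection{Conservative perturbations of order zero}

Gassot and Laurens \cite{GL} studied the equation
\begin{equation}\label{PBO}
\partial_t u=H\partial_x^2u-2u\partial_xu+Au,
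\end{equation}
where $A$ is a Fourier multiplier with bounded symbol. They proved global well-posedness in $H^s(\T)$ for $-\frac12<s<0$ by means of an exponential a-priori bound, and posed the growth of Sobolev norms for \eqref{PBO} as an open question. Growth is easy to produce if $A$ injects energy, as $Au=u$ does. The substance of the question lies in the following class.

\begin{definition}[Conservative perturbations]\label{def:A}
For a bounded sequence $b=(b_n)_{n\ge1}$, define
\[
\wh{A_bf}(\pm n)=\pm ib_n\wh f(\pm n)\quad\text{for }n\geq1,\qquad \wh{A_bf}(0)=0 .
\]
We call $A_b$ \emph{conservative} if $b$ is real.
\end{definition}

For such $A=A_b$, equation \eqref{PBO} conserves the mean, the $L^2$ norm, and the Hamiltonian
\begin{equation}\label{Hb}
\mc H_b(u)=\sum_{n\ge1}\Big(n+\frac{b_n}{n}\Big)\wh u(n)\wh u(-n)-\frac1{6\pi}\int_0^{2\pi}u^3\,\dd x .
\end{equation}
In particular, smooth solutions stay bounded in $H^{1/2}(\T)$. Both physical models that motivate \cite{GL} belong to this class.

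\begin{example}
In a moving frame, the intermediate long wave (ILW) equation of depth $\delta>0$ corresponds to $b_n=2n^2/(e^{2\delta n}-1)$. Here $b_n\to0$.
\end{example}

\begin{example}
The Smith equation for continental-shelf waves \cite{Smith} corresponds to $b_n=n\sqrt{1+n^2}-n^2$. Here $b_n\to\frac12$.
\end{example}

\subsection{Main results}

We write $H^s_0$ for the space of real functions of mean zero, with the norm $\|u\|_{H^s}^2=\sum|n|^{2s}|\wh u(n)|^2$. Set $\vartheta=10^{-7}$.

\begin{theorem}[Polynomial growth]\label{t:main}
There is an absolute constant $s_0$ with the following property. Let $s\ge s_0$, let $\eps>0$, and let $b^0$ be a real sequence that converges to a limit $b_\infty\geq0$. Then there exist a real sequence $b$ with $\|b-b^0\|_{\ell^\infty}<\eps$ and a solution $u\in\mc C(\R;H^s_0)$ of \eqref{PBO} with $A=A_b$ such that
\begin{equation}\label{growth}
\limsup_{t\to+\infty}\ t^{-\vartheta}\|u(t)\|_{H^s}=\infty .
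\end{equation}
This solution is almost periodic with values in $H^3_0$. If $b_\infty=0$, it can be chosen with $\|u(0)\|_{H^s}<\eps$.
\end{theorem}

The theorem applies to perturbations of \eqref{BO}, of ILW at every depth, and of the Smith equation. A standard energy argument shows that growth can be no faster than polynomial.

\begin{proposition}[Upper bound]\label{p:upper}
Let $A$ be conservative and let $s\ge2$ be an integer. Solutions of \eqref{PBO} in $H^s_0$ are global, and satisfy $\|u(t)\|_{H^s}\le C(1+|t|)^{2s}$ with $C=C(s,\|b\|_{\ell^\infty},\|u(0)\|_{H^s})$.
\end{proposition}

We also deduce that a-priori bounds fail for a typical compact perturbation, even for small data. Let $c_0$ be the Banach space of real sequences that tend to zero.

\begin{corollary}[Generic instability]\label{c:generic}
Fix $s\geq s_0$. For every $b$ in a dense $G_\delta$ subset of $c_0$ and every $\eps>0$, equation \eqref{PBO} with $A=A_b$ has a smooth solution with $\|u(0)\|_{H^s}<\eps$ and $\sup_{t>0}\|u(t)\|_{H^s}>\eps^{-1}$.
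\end{corollary}

\begin{remark}
The multiplier in Theorem~\ref{t:main} is constructed together with the solution and depends on $s$. We do not decide whether the Smith equation itself has unbounded orbits. The theorem does rule out any subpolynomial bound for that equation which is stable under small changes of the symbol. Our $s_0$ is very large, and we have not optimized $\vartheta$.
\end{remark}

\subsection{Strategy of proof}

There are two obstacles to a transfer of energy. First, the dispersion relation of \eqref{BO} has no nontrivial resonances between three or four waves. Second, the Hamiltonian of \eqref{BO} is a strictly concave function of the actions. Moving a wave of amplitude $\eta$ therefore detunes a resonance by about $\eta^2$, and the coupling has to be stronger than this.

We use five-wave resonances between two high modes and three much lower modes, which we call \emph{pumps}. Pumps of amplitude $\rho$ produce a coupling of order $\rho^3$. We construct a chain of such resonances that leads from frequency $R^6$ to frequency $R^8$, with all pumps at frequencies $O(R^5)$. The pumps are small in $H^s$ if $\rho\ll R^{-5s}$. A wave at the top of the chain is large in $H^s$ if $\eta\gg R^{-8s}$. These conditions are compatible with $\eta^2\ll\rho^3$ because $15<16$.

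To obtain a single unbounded orbit, we add infinitely many chains at increasing scales. Between two such steps, we return to an approximately quasi-periodic solution. A chain involves polynomially many modes, whose amplitudes are only polynomially small. We therefore need a KAM scheme with very good dependence on the dimension.

After setting up coordinates in Section~\ref{s:charts}, we give such a scheme in Section~\ref{s:KAM}. The Fourier coefficients of the perturbation are measured in $\ell^p$ with $p<1$. At each step, we move the frequency at random and postpone the harmonics that have a small divisor. Because $p$ is small, the postponed part is much smaller than the loss caused by the remaining divisors. The resulting threshold does not depend on the dimension.

In Section~\ref{s:five}, we build the chain and a resonant normal form. All the couplings must be bounded from below, in the presence of everything constructed before. We achieve this by varying $b$ near the total frequency of each interaction, and computing the effect directly from the equation. In Section~\ref{s:transfer}, we tune the chain so that it behaves like a discrete Laplacian, which carries a wave from one end to the other. We pass to the limit in Section~\ref{s:proofs}.

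\subsection{Earlier work on stability and growth}

Most known results on Hamiltonian perturbations of \eqref{BO} express stability. Quasi-periodic solutions were constructed in \cite{LY}, and infinite-dimensional tori for generalized Benjamin--Ono equations in \cite{Huang}. Long-time stability of typical small solutions of the latter equations is proved in \cite{BeG}. The Nekhoroshev theorem of \cite{BaG} controls the actions near finite-gap tori in the energy space. For ILW, uniform-in-time bounds hold for $-\frac12<s\le0$ by \cite{HKV}, and the polynomial conservation laws control higher norms. For a damped Benjamin--Ono equation, bounds in $H^s$ with $s<\frac32$ are obtained in \cite{Gassot}. We are not aware of an earlier unbounded orbit for a conservative equation of the form \eqref{PBO}.

The search for unbounded orbits of Hamiltonian PDEs was promoted by Bourgain \cite{Bo00}, who gave examples for specially designed equations \cite{Bo96}; see also \cite{Hani}. Large but finite growth was proved for the cubic Schr\"odinger equation on $\T^2$ in \cite{CKSTT}, and with a convolution potential in \cite{Guardia}. On the circle, Giuliani \cite{Giuliani} obtained prescribed finite growth by choosing linear potentials and nonlinearities for which the resonant Hamiltonian is not convex. Unbounded orbits are known for the Szeg\H{o} equation \cite{GG} and for the Schr\"odinger equation on $\R\times\T^2$ \cite{HPTV}. Recently, Chen constructed them for the half-wave equation on $\T$ \cite{Chen1} and for the cubic Schr\"odinger equation on $\T^2$ \cite{Chen2}. Unlike \eqref{PBO}, these four models have many four-wave resonances.

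Several of our ideas have precedents. Almost periodic solutions were built by adding modes successively, with external parameters, in \cite{Po02}. See \cite{Bo05,BMP} for other constructions in which a Fourier multiplier is the parameter. Producing instability through a sequence of ever smaller conjugations goes back to Anosov and Katok \cite{AK}. Our KAM step follows the layout of \cite{Po96}, except for the treatment of small divisors. Eliminating only the far-from-resonant harmonics is a feature of renormalization schemes such as \cite{Koch}, and the use of a power $p<1$ is reminiscent of the fractional moment method \cite{AM}.

\section{Birkhoff coordinates and charts}\label{s:charts}

\subsection{The Birkhoff map}

Let $\mc X$ be the complexification of $H^{1/2}_0$, and let $\ms T_xu=u(\cdot+x)$. Equation \eqref{PBO} with $A=A_b$ is the Hamiltonian system of $\mc H_b$ for the form
\[
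\Omega=\sum_{n\geq1}\frac in\,\dd\wh u(n)\wedge\dd\wh u(-n).
\]
Let $\h^\sigma$ be the space of sequences with $\|z\|_{\h^\sigma}^2=\sum n^{2\sigma}|z_n|^2<\infty$. We abbreviate $\|z\|=\|z\|_{\h^1}$. On vectors and bounded sequences, $|\cdot|$ is the supremum norm and $|\cdot|_1$ is the $\ell^1$ norm.

The proof of Theorem~\ref{t:main} uses integrability only through the following result.

\begin{proposition}[\cite{GK} and {\cite[Theorem 1.1]{GKTa}}]\label{p:birkhoff}
The Birkhoff map extends to a biholomorphic map $\Phi:u\mapsto(\zeta,\bar\zeta)$ between neighborhoods of zero in $\mc X$ and $\h^1\times\h^1$. It sends real functions to conjugate pairs, and transforms $\Omega$ into $i\sum\dd\zeta_n\wedge\dd\bar\zeta_n$. With $I_n=\zeta_n\bar\zeta_n$, we have $\frac1{4\pi}\int u^2\,\dd x=\sum nI_n$ and
\begin{equation}\label{HBO}
\mc H_0\circ\Phi^{-1}=\sum_{n\geq1}n^2I_n-\sum_{n,k\ge1}\min\{n,k\}I_nI_k .
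\end{equation}
\end{proposition}

Since $\frac1{4\pi}\int u^2$ generates translations, $\zeta_n(\ms T_xu)=e^{inx}\zeta_n(u)$. Hence $\dd\Phi(0)$ is diagonal and symplectic. After multiplying each $\zeta_n$ by a constant of modulus one, we may assume that $\dd\zeta_n(0)[u]=\wh u(n)/\sqrt n$.

\subsection{Charts}

For $d\ge1$, let $E_d$ be the space of points $w=(\theta,y,z,\bar z)$, where $\theta,y\in\C^d$ and where $z,\bar z\in\h^1$ are independent sequences indexed by $n>d$. Its norm is $\max\{|\theta|,|y|,\|z\|,\|\bar z\|\}$. A point is \emph{real} if $\theta,y$ are real and $\bar z$ is the conjugate of $z$. We write $(\theta,0)$ for $(\theta,0,0,0)$, and $\be_n$ for the unit vector with $z_n=1/n$. We use the form $\Omega_d=\sum\dd y_j\wedge\dd\theta_j+i\sum\dd z_n\wedge\dd\bar z_n$, for which
\[
X_F=(\partial_yF,\,-\partial_\theta F,\,i\partial_{\bar z}F,\,-i\partial_zF),\qquad\{F,G\}=\dd F[X_G].
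\]
With $\kappa=(1,2,\dots,d)$, translations act by
\[
\ms T_xw=\big(\theta+x\kappa,\ y,\ (e^{inx}z_n),\ (e^{-inx}\bar z_n)\big).
\]
Our standard domains are
\[
\mc D(a,r)=\big\{w:\ \Im\theta\in(-r,r)^d+[-a,a]\kappa,\ \ |y|,\|z\|,\|\bar z\|<r\big\}.
\]
The parameter $\xi=(\xi_n)_{n\geq1}$ ranges over a complex ball $\mc B(\xi^*,\delta)\subset\ell^\infty$. We set
\[
\omega_n=n^2+\xi_n,\qquad N_\xi=\sum_{n\le d}\omega_ny_n+\sum_{n>d}\omega_nz_n\bar z_n .
\]

By a \emph{Hamiltonian} we mean a holomorphic function $F$ of $(w,\xi)$ that is $2\pi$-periodic in $\theta$ and invariant under $\ms T_x$, and whose vector field is a bounded map into $E_d$. We write $|X_F|$ for the supremum of its norm, and we ignore additive functions of $\xi$. We give degree $1$ to $z,\bar z$ and degree $2$ to $y$, and denote the part of $F$ of degree $j$ by $F_j$. Cauchy's formula gives $|X_{F_j}|\le|X_F|$. The bracket of terms of degrees $j$ and $j'$ has degree $j+j'-2$.

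\begin{definition}\label{d:chart}
A \emph{chart} of dimension $d$ and factor $\mu>0$ consists of holomorphic maps $(w,\xi)\mapsto\Psi_\xi(w)\in\mc X$ and $\xi\mapsto b(\xi)\in\ell^\infty$, and of a Hamiltonian $F$, all real for real arguments. We require that $\Psi_\xi$ is periodic in $\theta$, commutes with translations, has invertible differential, and satisfies
\[
\Psi_\xi^*\Omega=\mu^2\Omega_d,\qquad \mc H_{b(\xi)}\circ\Psi_\xi=\mu^2(N_\xi+F).
\]
\end{definition}

Differentiating the last identity shows that $u=\Psi_\xi(w)$ satisfies
\begin{equation}\label{PDE}
H\partial_x^2u-\partial_x(u^2)+A_{b(\xi)}u=\dd\Psi_\xi(w)\,[X_{N_\xi}(w)+X_F(w)]
\end{equation}
in the sense of distributions, whenever $z,\bar z$ are finitely supported.

All the changes of variables below are holomorphic in the parameter, commute with translations, and preserve real points for real parameters. This will be clear from their construction. Changes of parameter rely on the following consequence of the contraction principle. If $v$ is holomorphic on $\mc B(\xi^*,2\delta)$ and $|v|\le\delta/4$, then $\id+v$ has a holomorphic, $2$-Lipschitz right inverse on $\mc B(\xi^*,\delta)$.

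\subsection{Frequency localization}

Translation invariance converts analyticity in $\theta$ into decay in the Fourier variable.

\begin{lemma}\label{l:loc}
Let $0<a\le1$, $m\in\Z$, $s\geq\frac12$, and $f\in\mc X$. Suppose that $x\mapsto e^{-imx}\ms T_xf$ extends holomorphically to $|\Im x|<a$, with norm at most $M$. Then
\begin{gather}
\sum_l|l|e^{2a|l-m|}|\wh f(l)|^2\le2M^2,\label{loc1}\\
\|f\|_{H^s}\lesssim_sMa^{-s}\ \text{ if }m=0,\qquad \|f\|_{L^\infty}\lesssim Ma^{-2}m^{-1/2}\ \text{ if }m\ge1.\label{loc2}
\end{gather}
The first two bounds also hold on $\h^1\times\h^1$, with $\h^{s+1/2}$ in place of $H^s$.

Let $S$ be an operator from one of these two spaces to the other. If $\ms T_xS\ms T_{-x}$ extends in the same way, then $S$ has norm $\lesssim_{s,a}M$ between the corresponding spaces $H^s$ and $\h^{s+1/2}\times\h^{s+1/2}$.
\end{lemma}

\begin{proof}
The Fourier coefficients of the extension are $e^{i(l-m)x}\wh f(l)$. Letting $x\to\pm ia$ gives \eqref{loc1}, and \eqref{loc2} follows because $m\le|l|(1+|l-m|)$ for $l\neq0$. Similarly, the entries of $S$ in the normalized Fourier bases are at most $Me^{-a|l-n|}$, where $\bar z_n$ is given the index $-n$. The last claim then follows from Schur's test.
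\end{proof}

Consider a derivative of a chart with respect to some of the variables $z_n,\bar z_n$, evaluated at $(\theta,y,0,0)$. It satisfies the hypothesis of the lemma, where $m$ is the sum of the indices of the $z_n$ minus the sum of the indices of the $\bar z_n$. The extension is the same derivative at $(\theta+x\kappa,y,0,0)$.

\subsection{The homological equation}

If $\{\chi,N_\xi\}=G$ and $\phi^t_\chi$ is the flow of $X_\chi$, then
\begin{equation}\label{Lie}
(N_\xi+F)\circ\phi^1_\chi=N_\xi+F\circ\phi_\chi^1-\int_0^1G\circ\phi^t_\chi\,\dd t .
\end{equation}
For $d'\geq d$, a point $\psi\in\T^{d'}$ acts on $E_d$ by adding $\psi_n$ to $\theta_n$ for $n\le d$, and by multiplying $z_n,\bar z_n$ by $e^{\pm i\psi_n}$ for $d<n\le d'$. We say that $G$ has \emph{charge} $k\in\Z^{d'}$ if this action multiplies $G$ by $e^{ik\cdot\psi}$.

We will always keep the frequencies of the unused modes at integer values. As a result, there is only one small divisor for each charge.

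\begin{lemma}\label{l:hom}
There is an absolute constant $C_0\geq 1$ with the following property. Let $\xi'$ be real and supported in $[1,d']$. Let $G$ be a Hamiltonian that is homogeneous of degree at most $6$ and has charge $k$. Let $K\ge\max\{1,|k|_1\}$ and $0<\gamma\le1$. Suppose that one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\dist(k\cdot\xi',\Z)\ge\gamma$;
\item $k\cdot\xi'=0$, and $G$ has mean zero along the $2\pi$-periodic flow of $N_0$.
\end{enumerate}
Then for $|\xi-\xi'|<\gamma/(C_0K)$, the equation $\{\chi,N_\xi\}=G$ has a solution of the same degree and charge, with $|X_\chi|\le C_0\gamma^{-1}|X_G|$. In case \textup{(ii)}, $\chi$ has mean zero as well.
\end{lemma}

\begin{proof}
The flow $\phi^t$ of $N_{\xi'}$ is isometric and preserves the domain, and $G\circ\phi^{2\pi}=e^{2\pi ik\cdot\xi'}G$. In the two cases, define respectively
\[
\mc SG=\frac1{e^{2\pi ik\cdot\xi'}-1}\int_0^{2\pi}G\circ\phi^t\,\dd t,\qquad \mc SG=\frac1{2\pi}\int_0^{2\pi}t\,G\circ\phi^t\,\dd t .
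\]
Then $\{\mc SG,N_{\xi'}\}=G$ and $|X_{\mc SG}|\lesssim\gamma^{-1}|X_G|$.

Next, let $\mc RG=\{G,N_\xi-N_{\xi'}\}$. For complex times $|t|\le(K|\xi-\xi'|)^{-1}$, the flow of $N_\xi-N_{\xi'}$ multiplies the angular factor of $G$, and each $z_n,\bar z_n$, by numbers of modulus at most $e$. Since $X_G$ is a polynomial of bounded degree, Cauchy's estimate in $t$ gives $|X_{\mc RG}|\lesssim K|\xi-\xi'|\,|X_G|$. Both $\mc R$ and $\mc S$ preserve the degree, the charge, and the mean-zero condition. We may therefore take $\chi=\mc S\sum_{j\geq0}(-\mc R\mc S)^jG$.
\end{proof}

\section{A KAM scheme in arbitrary dimension}\label{s:KAM}

\subsection{The iteration}

Fix $0<p\le\frac1{400}$; its value is chosen in Section~\ref{s:five}. Write $F=\sum_{k\in\Z^d}F^{(k)}$, where $F^{(k)}$ is the harmonic proportional to $e^{ik\cdot\theta}$, and set
\[
\|F\|_p=\Big(\sum_{k\in\Z^d}|X_{F^{(k)}}|^p\Big)^{1/p}.
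\]
Each supremum is taken over both $w$ and $\xi$. We have $|X_F|\le\|F\|_p$, and $\|\cdot\|_p^p$ is subadditive.

Suppose that we pass from $\mc D(a,r)$ to $\mc D(a,r-\sigma)$. Then the $k$-th harmonic gains a factor $e^{-\sigma|k|_1}$. Cauchy's estimate for each pair of harmonics gives $\|\{F,\chi\}\|_p\le2\sigma^{-1}\|F\|_p\|\chi\|_p$. Applying this $j$ times with $\sigma/j$, we get
\begin{equation}\label{adj}
\tfrac1{j!}\big\|\{\cdots\{F,\chi\},\dots,\chi\}\big\|_p\le\big(2e\sigma^{-1}\|\chi\|_p\big)^j\|F\|_p
\end{equation}
for the $j$-fold bracket. These bounds do not involve $d$ or $a$.

\begin{proposition}\label{p:KAM}
There is $\eps_*>0$, depending only on $p$, with the following property. Let $d\geq1$, $a\ge0$, $0<\delta_0\le1$, $0<\eps_0\le\eps_*$, and $\eps_0^{1/200}\le r\le1$. Let $\xi^0$ be real and supported in $[1,d]$. Let $F$ be a real Hamiltonian on $\mc D(a,r)\times\mc B(\xi^0,\delta_0)$ with
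\[
\|F\|_p\le\delta_0\eps_0^{14}.
\]
Set $\eps_{\nu+1}=\eps_\nu^{1.1}$. Then there are nested balls $\mc B_\nu=\mc B(\xi^\nu,\delta_\nu)$ with real centers supported in $[1,d]$, maps $\pi^\nu:\mc B_\nu\to\mc B_0$, and symplectic maps $\Gamma^\nu_\xi:\mc D(a,r/2)\to\mc D(a,r)$ for $\xi\in\mc B_\nu$, such that
\begin{gather*}
(N+F)_{\pi^\nu(\xi)}\circ\Gamma^\nu_\xi=N_\xi+F^\nu,\qquad|X_{F^\nu}|\le2,\qquad|X_{F^\nu_{\le2}}|\le3\eps_\nu^{10},\\
|\Gamma^\nu-\id|+\|\dd\Gamma^\nu-\id\|\le\eps_0^8 .
\end{gather*}
Moreover, $\delta_\nu\ge\eps_\nu^{31p}$ for all large $\nu$.
\end{proposition}

\begin{proof}
Constants in this proof depend only on $p$. Let $r_0=r$ and
\begin{gather*}
\sigma_\nu=2^{-\nu-4}r,\qquad r_{\nu+1}=r_\nu-2\sigma_\nu,\qquad K_\nu=3\sigma_\nu^{-1}\log(1/\eps_\nu),\\
\gamma_\nu=\delta_\nu\eps_\nu^{3p},\qquad\delta_{\nu+1}=\gamma_\nu/(2C_0K_\nu).
\end{gather*}
For small $\eps_*$ we have $2C_0K_j\le3^j\eps_0^{-1/100}$. Since $\nu+1\le5(1.1)^\nu$, it follows that $\prod_{j\le\nu}2C_0K_j\le\eps_\nu^{-1/10}$. We also have $\prod_{j<\nu}\eps_j^{3p}\ge\eps_\nu^{30p}$. Therefore
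\begin{equation}\label{KAMpar}
\sigma_\nu\ge\eps_\nu^{1/10},\qquad\gamma_\nu\ge\delta_{\nu+1}\ge\delta_0\eps_\nu^{1/5}.
\end{equation}
The first product is $e^{O(\nu^2)}$ for fixed $\eps_0$, which gives $\delta_\nu\ge\eps_\nu^{31p}$ for large $\nu$.

Let $(m_0,m_1,m_2)=(14,12,10)$. We prove by induction that, on $\mc D(a,r_\nu)\times\mc B_\nu$,
\begin{equation}\label{KAMind}
\|F^\nu_j\|_p\le\delta_0\eps_\nu^{m_j}\quad(j=0,1,2),\qquad\|F^\nu_{\geq3}\|_p^p\le\delta_0^p\Big(\eps_0^{14p}+\sum_{j<\nu}\eps_j^{9p}\Big).
\end{equation}
The last quantity is at most $\delta_0^p$. We drop the index $\nu$ and write $+$ for $\nu+1$.

Choose the first $d$ coordinates of $\xi^+-\xi^\nu$ independently and uniformly in $[-\delta/2,\delta/2]$, and set the others to zero. Call $k\ne0$ \emph{bad} if $\dist(k\cdot\xi^+,\Z)<\gamma$. Conditioning on all but one coordinate, we see that each $k$ is bad with probability at most $4\gamma/\delta=4\eps^{3p}$. The numbers $|X_{F_j^{(k)}}|$ do not depend on $\xi^+$, so
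\[
\mathbb E\sum_{j=0}^2\ \sum_{k\text{ bad}}\Big(\frac{|X_{F_j^{(k)}}|}{\delta_0\eps^{m_j}}\Big)^p\le12\eps^{3p}.
\]
Fix a value of $\xi^+$ for which the double sum is at most $12\eps^{3p}$. Let $F^\flat$ be the sum of the harmonics of $F_{\le2}$ that are bad or satisfy $|k|_1>K$. On $\mc D(a,r_\nu-\sigma)$, we have
\begin{equation}\label{flat}
\|F_j^\flat\|_p\lesssim\delta_0\eps^{m_j+3}.
\end{equation}

By translation invariance, the zero harmonic of $F_{\le2}$ is $\sum_{n\le d}v_ny_n+\sum_{n>d}v_nz_n\bar z_n$, where $|v(\xi)|\le|X_{F_2}|/r_\nu\le\delta_+/4$. Let $G$ be the sum of the remaining harmonics of $F_{\le2}$. Lemma~\ref{l:hom} provides a real solution of $\{\chi,N_\xi\}=G$ on $\mc B(\xi^+,2\delta_+)$, and \eqref{KAMpar} gives
\[
\sigma^{-1}\|\chi_j\|_p\lesssim\eps^{m_j-0.3}\quad(j=0,1,2).
\]
Thus $\phi^1_\chi$ maps $\mc D(a,r_+)$ into $\mc D(a,r_\nu)$. By \eqref{Lie} and \eqref{adj},
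\[
(N_\xi+F)\circ\phi_\chi^1=N_{\xi+v(\xi)}+F^\flat+F_{\ge3}+\{F_{\ge3},\chi\}+F^\sharp,\qquad\|F^\sharp\|_p\lesssim\delta_0\eps^{19}.
\]
Take $\xi+v(\xi)\in\mc B(\xi^+,\delta_+)$ as the new parameter. Since $\{F_{\geq3},\chi_j\}$ has degree at least $j+1$, we obtain from \eqref{flat} that
\[
\|F_0^+\|_p\lesssim\delta_0\eps^{17},\qquad\|F_1^+\|_p\lesssim\delta_0\eps^{13.7},\qquad\|F^+_2\|_p\lesssim\delta_0\eps^{11.7}.
\]
These exponents exceed $1.1m_j=15.4,\ 13.2,\ 11$. The part of degree at least three changes by $O(\delta_0\eps^{9.7})$. This proves \eqref{KAMind}.

The composition $\Gamma^\nu$ of the flows moves the points of $\mc D(a,3r/4)$ by at most $\eps_0^9$. Cauchy's estimate bounds its differential.
\end{proof}

\subsection{Towers of approximate tori}

We will not let the iteration converge. Instead, we stop it at a late step and add a resonant chain. The next definition records what is needed for this. For a chart, set
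\[
g_n(\theta)=\frac{1}{\mu\sqrt n}\,\partial_{z_n}\Psi_\xi(\theta,0)\big|_{x=0}=\frac{\sqrt n}{\mu}\,\dd\Psi_\xi(\theta,0)[\be_n]\big|_{x=0}.
\]

\begin{definition}\label{d:tower}
A \emph{tower} is a sequence of charts $(\Psi^\nu,b^\nu,F^\nu)$ on $\mc D(0,r)\times\mc B(\xi^\nu,\delta_\nu)$, with the same $d,\mu,r$, together with numbers $\eps_\nu\to0$, such that:
\begin{enumerate}[label=(T\arabic*)]
\item Each $\xi^\nu$ is real and supported in $[1,d]$. The quantities $\xi^\nu$, $b^\nu$, $\Psi^\nu$, $(\dd\Psi^\nu)^{-1}$, and $X_{F^\nu}$ are bounded uniformly in $\nu$.
\item $|X_{F^\nu_{\le2}}|\le3\eps_\nu^{10}$ and $\eps_\nu^{31p}\le\delta_\nu\le1$.
\item For some $n_*$, we have $\sup|g_n-1|<\frac1{10}$. The supremum is over all $\nu$, all $n\ge n_*$, and all real $\theta$ and $\xi$.
\end{enumerate}
The \emph{members} of the tower are the triples $(U,\omega,b)$ given by
\[
U(\theta)=\Psi^\nu_{\xi^\nu}(\theta,0)\quad(\theta\in\T^d),\qquad\omega=(n^2+\xi^\nu_n)_{n\le d},\qquad b=b^\nu(\xi^\nu).
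\]
\end{definition}

By \eqref{PDE}, the function $U(\omega t)$ solves \eqref{PBO} with $A=A_b$ up to an error $O(\eps_\nu^{10})$ in $\mc X$. By Lemma~\ref{l:loc}, the members of a tower are uniformly bounded and uniformly Lipschitz as maps from $\T^d$ into any Sobolev space.

\begin{lemma}[The first tower]\label{l:first}
For small $h>0$, there is a tower of dimension one whose members satisfy $\sup_n|b_n-2h^2|\le h^{9/4}$ and $\|U(\theta)\|_{H^s}\lesssim_sh$.
\end{lemma}

\begin{proof}
The vector field of $(\mc H_b-\mc H_0)\circ\Phi^{-1}$ is $\dd\Phi(u)[A_bu]$. Hence this function equals $\sum b_nI_n$ plus a remainder of size $O(|b|\,\|(\zeta,\bar\zeta)\|^3)$, whose vector field is $O(|b|\,\|(\zeta,\bar\zeta)\|^2)$. Let $\mu=h^{5/4}$ and define $\Theta_0$ by
\[
\zeta_1,\bar\zeta_1=(h^2+\mu^2y)^{1/2}e^{\pm i\theta},\qquad(\zeta_n,\bar\zeta_n)=\mu(z_n,\bar z_n)\quad(n\geq2).
\]
The quartic term in \eqref{HBO} becomes $-h^4-2h^2\mu^2(y+\sum z_n\bar z_n)+O(\mu^4)$. Put $b_n(\xi)=2h^2+\xi_n$ for $|\xi|<\delta_0=h^{9/4}$. Then $\Phi^{-1}\circ\Theta_0$ is a chart, and $|X_F|\lesssim\mu^2+h^5\mu^{-2}\lesssim h^{5/2}$ on $\mc D(1,2)$. It follows that $\|F\|_p\lesssim h^{5/2}$ on $\mc D(1,1)$.

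Proposition~\ref{p:KAM} applies with $\eps_0=h^{1/60}$. After discarding finitely many of them, the charts $\Phi^{-1}\circ\Theta_0\circ\Gamma^\nu$ satisfy (T1) and (T2). The bound on $U$ follows from \eqref{loc2}.

For (T3), let $|\Im\theta|\le\frac12$. The $(\theta,y)$ components of $\dd\Gamma^\nu(\theta+x\kappa,0)[\be_n]$ are bounded for $|\Im x|\le\frac12$ and proportional to $e^{-inx}$. They are therefore $O(e^{-n/2})$ at $x=0$. For $n\geq n_*(h)$, we get $\dd(\Theta_0\circ\Gamma^\nu)(\theta,0)[\be_n]=\mu(\be_n+O(\eps_0))$. Since $\dd\Phi^{-1}=\dd\Phi^{-1}(0)+O(h)$, the second bound in \eqref{loc2} gives $g_n=1+O(\eps_0)$.
\end{proof}

The next two sections are devoted to the following statement.

\begin{proposition}[Inductive step]\label{p:step}
There are absolute constants $p$ and $s_0\geq3$ such that the following holds for $s\ge s_0$. Fix a tower of dimension $d$, and let $(U,\omega,b)$ be its $\nu$-th member. For each large $\nu$, there exist a tower of dimension $d'>d$ and a time $t'>0$ such that
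\begin{gather}
|b'-b|+|\omega'_{\le d}-\omega|+\sup_{\theta\in\T^{d'}}\|U'(\theta)-U(\theta_{\le d})\|_{H^3}+\|U'(0)-U(0)\|_{H^s}\to0,\label{close}\\
t'\to\infty,\qquad(t')^{-\vartheta}\|U'(\omega't')\|_{H^s}\to\infty\label{large}
\end{gather}
as $\nu\to\infty$, uniformly over the members $(U',\omega',b')$ of the new tower. The subscript $\le d$ denotes the first $d$ coordinates.
\end{proposition}

\section{Five-wave resonances}\label{s:five}

\subsection{Scales}

Fix a tower. We denote its $\nu$-th chart by $(\Psi,b,F)$ and the corresponding ball by $\mc B(\xi^*,\delta)$. Set
\begin{gather*}
\rho=\eps_\nu,\qquad\eta=\rho^{1.55},\qquad\tau=\rho^{10^{-6}},\\
R=\big\lfloor(\eta\tau^{1/2})^{-1/(8s)}\big\rfloor,\qquad L=\lceil\log^2\rho\rceil,\qquad d'=9LR^8 .
\end{gather*}
We always assume that $\nu$ is large. Constants in $O(\cdot)$ and $\lesssim$ may depend on the tower and on $s$, but not on $\nu$. A quantity is \emph{negligible} if it is $O(\rho^j)$ for every $j$. An example is $e^{-cL}$ with $c>0$ fixed.

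We use one more small constant $\alpha$, and two ways of recording small losses:
\begin{align*}
X\preceq Y&\quad\text{means}\quad X\lesssim\rho^{-Cp}\,Y,\ \text{ where $C$ depends only on $\alpha$};\\
X\lessapprox Y&\quad\text{means}\quad X\lesssim\rho^{-C\alpha}\,Y,\ \text{ where $C$ is absolute}.
\end{align*}
The first is used in this section and the second in Section~\ref{s:transfer}. Only finitely many exponents $C$ occur, and they do not depend on the tower. We first choose $\alpha$ so that every $C\alpha$ is less than $10^{-7}$. We then choose $p$ so that every $Cp$ is less than $\alpha/10$. Finally, we set $s_0=4/(\alpha p)$. For $s\geq s_0$ this ensures that
\begin{equation}\label{dprime}
d'\le\rho^{-2/s}\le\rho^{-\alpha p/2}.
\end{equation}

\subsection{The resonant chain}

Let $e_n$ denote the standard basis vectors of $\Z^{d'}$. The set of \emph{pumps} is
\[
\mc M=\{Lm:\ m\in\Z,\ R\le m\le C_1R^5,\ 6\nmid m\},
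\]
where $C_1$ is a large absolute constant.

\begin{lemma}\label{l:chain}
There are distinct sites $n_1,\dots,n_{2P-1}\in6L\Z\cap[LR^6,7LR^8]$ with $n_1\le7LR^6$ and $n_{2P-1}\ge LR^8$, and vectors $\ell_1=0,\ell_2,\dots,\ell_{2P-1}\in\Z^{\mc M}$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $n_i-n_1=\sum_mm\ell_{i,m}$ and $n_i^2-n_1^2=\sum_mm^2\ell_{i,m}$;
\item $\ell_{i+1}-\ell_i=\pm(e_{m_3}-e_{m_1}-e_{m_2})$ for some pumps with $m_3\notin\{m_1,m_2\}$;
\item $|\ell_i-\ell_j|_1\ge4$ whenever $|i-j|\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity we may take $L=1$. Join two distinct points $n,n'\in6\Z\cap[R^6,7R^8]$ by an edge if there is $\ell\in\Z^{\mc M}$ with
\[
|\ell|_1\le3,\qquad n'-n=\sum m\ell_m,\qquad n'^2-n^2=\sum m^2\ell_m .
\]
If the entries of $\ell$ had one sign, or if $\ell=e_m-e_{m'}$, then dividing the two equations would give $n+n'\le2C_1R^5$. This is impossible, so $\ell$ has the form in (ii).

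It suffices to find a path from $\{n\le7R^6\}$ to $\{n\ge2R^8\}$. Indeed, take a shortest such path, and let $\ell_i$ be the partial sums of the vectors on its edges. Then (i) and (ii) hold, and (iii) holds because a shortest path has no chords. If the number of vertices is even, we delete the last one, which moves the endpoint by $O(R^5)$.

Call an integer \emph{balanced} if it equals $vv'$ with $v\equiv v'\equiv1\pmod 6$ and $v,v'\in[R^3/2,2R^4]$. Given $N\in[R^6,R^8]$, let $a$ be the least positive integer with $a\equiv1\pmod6$ and $a^2\ge N$. Let $t$ be the largest multiple of $6$ with $t^2\le a^2-N$. Then $t=O(\sqrt a)$, and $(a-t)(a+t)$ is a balanced number in $[N,N+12t+36]$. Hence the gaps between balanced numbers in $[R^6,R^8]$ are $O(R^2)$.

Let $n'=6vv'$, where $vv'\in[R^6,R^8]$ is balanced. Let $j=6ux$, where $u\equiv x\equiv1\pmod6$ and $R\le u,x\lesssim R$. We claim that $n'$ is joined to $n=n'-j$. Put
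\[
m_1=4uv-j,\qquad m_2=9xv'-j,\qquad m_3=4uv+9xv'-j .
\]
These numbers are congruent to $4,3,1$ modulo $6$, and they lie in $\mc M$ if $C_1$ is large. Since $4uv\cdot9xv'=jn'$, we have
\[
m_3-m_1-m_2=j,\qquad m_3^2-m_1^2-m_2^2=2jn'-j^2=n'^2-n^2 .
\]
This proves the claim.

Finally, let $q$ and $q'=q+6g$ be consecutive balanced numbers in $[R^6,R^8]$, so that $0<g\lesssim R^2$. Put $u=6R+1$ and $u'=u+6$. For $k\in\Z$, put $x'=g+uk$ and $x=x'+6k$. Then $u'x'-ux=q'-q$. Choose $k$ so that $x'\equiv1\pmod6$ and $CR\le x'<CR+6u$, where $C$ is a large absolute constant. Since $k\geq-g/u$, we also have $R\le x\lesssim R$. By the claim, $6q$ and $6q'$ have the common neighbor $6q-6ux=6q'-6u'x'$. These two-step paths join up to give the required path.
\end{proof}

For each $i\le2P-2$, label $\{n_i,n_{i+1}\}=\{n,n'\}$ so that, with the pumps from (ii),
\begin{equation}\label{link}
l_i:=n+m_3=n'+m_1+m_2,\qquad n^2+m_3^2=n'^2+m_1^2+m_2^2 .
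\end{equation}
We associate to this link the monomial and the window
\[
M_i=z_nz_{m_3}\bar z_{n'}\bar z_{m_1}\bar z_{m_2},\qquad W_i=\{l\in\Z:|l-l_i|\le L/2\}.
\]
The number $l_i$ lies in $[LR^6,8LR^8]$, and is a multiple of $L$ but not of $6L$. Therefore
\begin{equation}\label{sep}
\dist(n,W_i)\ge L/2\quad\text{if $n$ is a pump, a site of the chain, or larger than $d'$}.
\end{equation}

Define the lattice
\[
\Lambda=\Big\{\sum_ia_i(e_{n_i}-\ell_i):\ a_i\in\Z,\ \sum_ia_i=0\Big\}\subset\Z^{d'}.
\]
Let $[G]$ be the average of $G$ over the flow of $N_0$ and over the subgroup of $\T^{d'}$ that annihilates $\Lambda$. We call $G$ \emph{resonant} if $G=[G]$. As these actions are symplectic, $[\{G,\chi\}]=0$ whenever $G$ is resonant and $[\chi]=0$.

A resonant monomial has charge in $\Lambda$, so it does not depend on $\theta$. The indices of its factors $z_n$ have the same sum, and the same sum of squares, as those of its factors $\bar z_n$. Let us call $y_n$ and $z_n\bar z_n$ the \emph{actions}. We deduce the following fact.
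\begin{equation}\label{trivial}
\parbox{0.8\textwidth}{A resonant monomial is a product of actions if it has at most one factor $\bar z_n$, or if it has at most four factors $z_n,\bar z_n$ in total.}
\end{equation}

\subsection{Normal form}

Let
\[
\wt{\mc D}=\{w\in E_d:\ |\Im\theta|<r/4,\ |y|<\rho^{2\alpha},\ \|z\|,\|\bar z\|<\rho^\alpha\}.
\]

\begin{proposition}\label{p:NF}
There is a chart $(\wt\Psi,\wt b,\wt F)$ of dimension $d$ and factor $\mu$ on $\wt{\mc D}\times\mc B(\xi^c,\rho^{2\alpha})$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The center $\xi^c$ is real, supported in $[1,d']$, and orthogonal to $\Lambda$. Moreover $|\xi^c-\xi^*|=o(1)$.
\item We have $\wt\Psi_\xi=\Psi_{\pi(\xi)}\circ\Gamma_\xi$, where $|\pi(\xi)-\xi^*|=o(\delta)$ and $|\wt b(\xi)-b(\pi(\xi))|\le\rho^\alpha$. The differential $\dd\Gamma$ and its inverse have norm at most $\rho^{-\alpha}$, and
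\[
|\Gamma-\id|\le\rho^{\alpha/2},\qquad\|\dd\Gamma[\be_n]-\be_n\|\le\rho^{\alpha/2}\quad\text{for }n\ge R .
\]
\item We have $\wt F=Z+Q+\mc E$. Here $Z$ is a resonant polynomial with terms of degrees $3$ to $6$, and $Q$ has degree at least $7$. They satisfy $|X_Z|+|X_Q|\le\rho^{-\alpha}$ and $|X_{\mc E}|\le\rho^9$.
\item The coefficient $c_i(\xi)$ of $M_i$ in $Z$ satisfies $|c_i(\xi)|\geq\rho^{2\alpha}$ for every $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the frequencies.} A real sequence $\xi'$ supported in $[1,d']$ is orthogonal to $\Lambda$ if and only if $\xi'_{n_i}=\xi'_{n_1}+\ell_i\cdot\xi'$ for $i\ge2$. Choose the other coordinates in $[1,d']$ independently and uniformly within $\rho^{33p}$ of those of $\xi^*$. As $|\ell_i|_1\le3d'$, we have $|\xi'-\xi^*|\le\rho^{32p}=o(\delta)$.

If $k\notin\Lambda$, then $k\cdot\xi'$ is a nonzero integer combination of the random coordinates. The number of $k\in\Z^{d'}$ with
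\begin{equation}\label{charges}
\sum_{n\le d}|k_n|\le L,\qquad\sum_{n>d}|k_n|\le6
\end{equation}
is at most $(2L+1)^d(2d'+1)^6\preceq1$. By a union bound, we can fix $\xi'$ so that $\dist(k\cdot\xi',\Z)\succeq1$ for all $k\notin\Lambda$ satisfying \eqref{charges}.

\emph{Step 2: an additional parameter.} Let $\beta$ be a real sequence supported in $\bigcup W_i$ with $|\beta|\le1$. All estimates will be uniform in $\beta$. Replacing $b(\xi)$ by $b(\xi)+\lambda\beta$ adds $\lambda\mc K$ to the Hamiltonian of the chart, where
\begin{equation}\label{K}
\mc K=\mc K^\beta=\mu^{-2}\sum_l\frac{\beta_l}l\,\wh\Psi(l)\wh\Psi(-l),\qquad X_{\mc K}=(\dd\Psi)^{-1}A_\beta\Psi .
\end{equation}
This vector field is bounded by (T1). By \eqref{loc1}, it is negligible at the points $(\theta,0)$ with $|\Im\theta|<3r/4$. Hence the vector field of $\mc K_0+\mc K_1$ is negligible for $|\Im\theta|<r/2$. Moreover,
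\[
\dd X_{\mc K}[\be_n]=(\dd\Psi)^{-1}\big(A_\beta\,\dd\Psi[\be_n]-\dd^2\Psi[\be_n,X_{\mc K}]\big).
\]
At real points $(\theta,0)$, this is negligible for all $n$ as in \eqref{sep}, uniformly in $n$, again by \eqref{loc1}. For these $n$, we conclude that
\begin{equation}\label{K2}
\text{the coefficient of $z_n\bar z_n$ in $[\mc K_2]$ is uniformly negligible.}
\end{equation}

\emph{Step 3: normalization.} We put $F_{\le2}+\lambda(\mc K_0+\mc K_1)$ into an error term. It is carried through all the changes of variables without being normalized. The remaining perturbation $F_{\ge3}+\lambda\mc K_{\ge2}$ is a sum of terms of \emph{bidegree} $(i,j)$, meaning $\lambda^i$ times a term of degree $j$. Here $j\ge2$ and $i+j\geq3$. We normalize the bidegrees with $i\le\lceil10/\alpha\rceil$ and $j\le6$ in lexicographic order. The number of steps depends only on $\alpha$.

Before each step, the perturbation has vector field $\preceq1$ on a domain of the form
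\[
|\Im\theta|<r',\qquad|y|<\varrho^2,\qquad\|z\|,\|\bar z\|,|\lambda|,|\xi-\xi'|<\varrho,
\]
with $\varrho\succeq1$. Let $G$ be its term of the current bidegree. By Cauchy's estimate, $|X_G|\preceq1$ for $|y|,\|z\|,\|\bar z\|,|\lambda|\le1$. After a fixed small reduction of $r'$, the harmonics $e^{ik\cdot\theta}$ of $G$ with $|k|_1>L$ are negligible. We move them to the error term. The remaining charges satisfy \eqref{charges}. Step 1 and Lemma~\ref{l:hom} then give $\chi$ with
\[
\{\chi,N_\xi\}=G-[G],\qquad[\chi]=0,\qquad|X_\chi|\preceq1,
\]
on a ball of radius $\succeq1$ about $\xi'$.

Since $i+j\ge3$, the $\theta$, $y$, and $z$ components of $X_\chi$ are $\preceq\varrho$, $\varrho^3$, and $\varrho^2$ on the domain above. We replace $\varrho$ by a smaller quantity that is still $\succeq1$. Then the flows $\phi_\chi^t$, $|t|\le1$, are defined and have differentials $\preceq1$. By \eqref{Lie}, composition with $\phi^1_\chi$ replaces $G$ by $[G]$, and otherwise changes only later bidegrees. We arrange that $r'$ stays above $r/4$ by a fixed amount.

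Let $\Gamma$ be the composition of these flows. It brings the Hamiltonian to the form
\[
N_{\xi+v(\xi,\lambda)}+Z+Q+\mc E .
\]
The resonant terms of degree two are actions by \eqref{trivial}, and make up $v$. We have included the terms with $i>\lceil10/\alpha\rceil$ in $\mc E$. For $|\lambda|\le\rho^\alpha$, we have $|v|\preceq|\lambda|$, $|X_Z|+|X_Q|\preceq1$, and $|X_{\mc E}|\preceq\rho^{10}$.

Let $\Gamma^0$ and $Z^0$ be the values of $\Gamma$ and $Z$ at $\lambda=0$. They do not depend on $\beta$. The generators of $\Gamma^0$ have degree at least three, so $\Gamma^0$ fixes the points $(\theta,0)$. They contain no term $y_jz_ne^{ik\cdot\theta}$ with $n\ge R$, since translation invariance would force $n=|k\cdot\kappa|\le dL$. Hence
\begin{equation}\label{Gamma0}
\dd\Gamma^0(\theta,0)[\be_n]=\be_n\quad\text{for }n\geq R .
\end{equation}
The bounds on $\Gamma$ in (b) follow by Cauchy's estimate whenever $|\lambda|\le\rho^\alpha$.

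A generator $\lambda\chi$ with $i=1$ changes the terms of order $\lambda$ and degree at most $6$ only through $\lambda\{N_\xi+Z^0,\chi\}$, which has average zero. So the resonant terms of order $\lambda$ are exactly those of $\lambda[\mc K_{\geq2}\circ\Gamma^0]$.

\emph{Step 4: the effect of a window.} Let $\ms k_{ij}$ be the coefficient of $M_i$ in $[\mc K^\beta_{\geq2}\circ\Gamma^0]$ at $\xi=\xi'$, where $\beta$ is the indicator function of $W_j$. We claim that
\begin{equation}\label{kii}
|\ms k_{ii}|\gtrsim(d')^{-3/2}.
\end{equation}

Let $\mc U=\Psi_{\xi'}\circ\Gamma^0$. Let $I$ be a list of at most three pumps or sites of the chain, with repetitions allowed, and let $\Sigma_I$ be its sum. By translation invariance,
\[
\partial_{z_I}\mc U(\theta,0)(x)=e^{i\Sigma_Ix}u_I(\theta+x\kappa)
\]
for a scalar function $u_I$. By Lemma~\ref{l:loc}, $|u_I|\preceq1$ on a strip that does not depend on $\nu$. In particular, the harmonics of $u_I$ with $|k|_1>L$ are negligible. Let $\|\cdot\|_W$ be the $\ell^1$ norm of the Fourier coefficients on $\T^d$. By \eqref{Gamma0}, (T1), and \eqref{loc2},
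\[
\|u_\emptyset\|_W\lesssim1,\qquad u_n=\mu\sqrt n\,g_n,\qquad\|g_n\|_W\lesssim1 .
\]

By \eqref{trivial}, each monomial of $Z^0$ has at least two factors among the $y_n$ and $\bar z_n$. Thus $X_{Z^0}$ vanishes on $\{y=0,\ \bar z=0\}$. We restrict the identity \eqref{PDE} for $\mc U$ to this set, and apply $\partial_{z_I}$ at $z=0$. The term $Q$ does not contribute. For $|I|\in\{2,3\}$, $|k|_1\le L$, and $l=\Sigma_I+k\cdot\kappa$, we get
\[
\Big(l^2+b_l-k\cdot\omega_{\le d}-\sum_{n\in I}\omega_n\Big)\wh{u_I}(k)=l\sum_{J\subset I}\wh{u_Ju_{I\setminus J}}(k)+O(\rho^8).
\]
The factor on the left is $\Delta_I+O(L\Sigma_I)$, where
\[
\Delta_I=\Sigma_I^2-\sum_{n\in I}n^2\ge LR\,\Sigma_I .
\]
It follows that
\[
\wh{u_I}(k)=\big(1+O(R^{-1})\big)\frac{\Sigma_I}{\Delta_I}\sum_{J\subset I}\wh{u_Ju_{I\setminus J}}(k)+O(\rho^8).
\]
The terms $J=\emptyset$ and $J=I$ contribute $O(R^{-1})\|u_I\|_W$ in norm, and can be absorbed. We solve first for two indices and then for three, using
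\[
\frac{a+b}{ab}+\frac{b+c}{bc}+\frac{c+a}{ca}=\frac{2(ab+bc+ca)}{abc}.
\]
This gives
\begin{equation}\label{bound}
u_{ab}=\mu^2\frac{a+b}{\sqrt{ab}}\big(g_ag_b+o(1)\big),\qquad u_{abc}=2\mu^3\frac{a+b+c}{\sqrt{abc}}\big(g_ag_bg_c+o(1)\big),
\end{equation}
where the errors are measured in $\|\cdot\|_W$ and are uniform in the indices.

Up to a negligible error, and a factor $2$ if $m_1=m_2$, the number $\ms k_{ii}$ is the average over $\theta\in\T^d$ of
\[
\mu^{-2}\,\partial_{z_n}\partial_{z_{m_3}}\partial_{\bar z_{n'}}\partial_{\bar z_{m_1}}\partial_{\bar z_{m_2}}\sum_{l\in W_i}\frac1l\,\wh{\mc U}(l)\,\wh{\mc U}(-l)\Big|_{(\theta,0)} .
\]
Expand by the Leibniz rule. Apart from $n+m_3=l_i$, every subsum of the list $(n,m_3,-n',-m_1,-m_2)$ is at most $l_i-LR$. By \eqref{loc1}, all terms are negligible except the one in which exactly $\partial_{z_n}\partial_{z_{m_3}}$ falls on $\wh{\mc U}(l)$. Since $\mc U$ is real, the average of that term is
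\[
\mu^{-2}\sum_{|k\cdot\kappa|\le L/2}\frac{\wh{u_{nm_3}}(k)\,\overline{\wh{u_{n'm_1m_2}}(k)}}{l_i+k\cdot\kappa}.
\]
The harmonics omitted from this sum are negligible. By \eqref{bound}, it equals
\[
\frac{2\mu^3l_i}{\sqrt{nn'm_1m_2m_3}}\Big(\frac1{(2\pi)^d}\int_{\T^d}g_ng_{m_3}\overline{g_{n'}g_{m_1}g_{m_2}}\,\dd\theta+o(1)\Big).
\]
By (T3), the integrand is within $(1.1)^5-1<\frac23$ of $1$. Since $l_i\ge\sqrt{nn'}$, this proves \eqref{kii}.

\emph{Step 5: conclusion.} Fix $\lambda=\rho^\alpha$, and let $\beta=\sum_jt_j\mathbf 1_{W_j}$ with $0\le t_j\le1/d'$. By Step 3, the coefficient of $M_i$ in $Z$ at $\xi'$ is
\[
c_i^0+\lambda\sum_j\ms k_{ij}t_j
\]
up to an error $\preceq\lambda^2$, where $c_i^0$ does not depend on $t$. Choose the $t_j$ independently and uniformly. By varying $t_i$ alone, we see that this expression has modulus less than $\lambda|\ms k_{ii}|/(2d')^2$ with probability at most $1/(2d')$. There are fewer than $d'$ links. By \eqref{kii}, we can fix $t$ so that all the coefficients have modulus $\succeq\lambda$ at $\xi'$.

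Let $\pi$ be the inverse of $\xi\mapsto\xi+v(\xi,\lambda)$. Set $\xi^c_n=\xi'_n$ for $n$ as in \eqref{sep}, and $\xi_n^c=\xi_n'+v_n(\xi',\lambda)$ for all other $n$. Then (a) holds. By \eqref{K2}, we have $|\xi^c-\xi'-v(\xi',\lambda)|\preceq\lambda^2$. Thus $|\pi(\xi)-\xi'|\preceq\lambda^2$ on $\mc B(\xi^c,\lambda^2)$. On this ball, the coefficients differ by $\preceq\lambda^2$ from their values at $\xi'$. This proves (d). With $\wt b=b\circ\pi+\lambda\beta$, properties (b) and (c) follow from Steps 1 and 3.
\end{proof}

\section{Transfer of energy along the chain}\label{s:transfer}

In this section we prove Proposition~\ref{p:step}. We write $\wt O(Y)$ for a quantity whose norm is $\lessapprox Y$. By \eqref{dprime}, absolute powers of $d'$ are $\lessapprox1$. So are all fixed powers of $L$, including $L^s$.

\subsection{The resonant terms}

We will give amplitude $\rho$ to the pumps. We call the variables $y$, and $z_n,\bar z_n$ with $n\notin\mc M$, \emph{small}.

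A nonzero element of $\Lambda$ involves at least two sites of the chain. So a resonant monomial of degree at most one in the small variables has charge zero. By translation invariance, it is then a product of pump actions. Combining this with \eqref{trivial} and Lemma~\ref{l:chain}(iii), we obtain the following description of $Z$.
\begin{itemize}
\item $Z_3=0$, and $Z_4$ is a quadratic form in the actions.
\item $Z_5=\sum_i(c_iM_i+\bar c_i\bar M_i)+Z_5'$, where $Z_5'$ has degree at least $3$ in the small variables. Here $\bar M_i$ is $M_i$ with $z$ and $\bar z$ exchanged, and $\bar c_i$ is the holomorphic function that is conjugate to $c_i$ for real $\xi$.
\item $Z_6$ is a cubic form in the pump actions plus a term $Z_6'$ of degree at least $2$ in the small variables.
\end{itemize}
By Proposition~\ref{p:NF} and Cauchy's estimate, each of these terms has vector field $\lessapprox1$ on the unit ball, and $1\lessapprox|c_i|\lessapprox1$.

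Let $I^0$ be the vector of actions that equals $\rho^2$ on $\mc M$ and zero elsewhere. The gradient $\nabla Z_4(I^0)$ with respect to the actions is $\wt O(\rho^2)$ in $\ell^\infty$. We use
\[
\hat\xi=\xi+\nabla Z_4(I^0)\in\mc B(\xi^c,\tfrac12\rho^{2\alpha})
\]
as the parameter of the chart $\wt\Psi$. For any sequence $\xi$, put
\[
V_i(\xi)=\rho^{-3}\big(\xi_{n_i}-\ell_i\cdot\xi-\xi^c_{n_1}\big),\qquad1\le i\le2P-1 .
\]
Note that $V(\xi^c)=0$. Let $\ms B(\hat\xi)$ be the tridiagonal matrix defined by
\[
\bar{\ms x}\cdot\ms B\ms x=\sum_iV_i(\hat\xi)\,\ms x_i\bar{\ms x}_i+\sum_i(c_iM_i+\bar c_i\bar M_i),
\]
where in the last sum the pump variables are replaced by $1$, and $(z_{n_i},\bar z_{n_i})$ by $(\ms x_i,\bar{\ms x}_i)$. This matrix is Hermitian for real $\hat\xi$.

\subsection{Tuning the chain}

We do not know the values of the couplings $c_i$. We will put large potentials on the even sites, chosen so that the odd sites interact with equal strength.

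Let $\ms J$ be the $P\times P$ tridiagonal matrix with diagonal $(2,\dots,2,1)$ and off-diagonal entries $-1$. An orthonormal basis of eigenvectors is given by
\[
f_j(i)=\frac2{\sqrt{2P+1}}\sin\frac{(2j-1)i\pi}{2P+1},\qquad1\le i,j\le P,
\]
with eigenvalues $2-2\cos\frac{(2j-1)\pi}{2P+1}$. The eigenvalues are separated by $\gtrsim P^{-2}$, and $f_j(1)\gtrsim P^{-3/2}$.

We also need the fact that
\begin{equation}\label{jac}
\text{the matrix $\big(f_j(i)^2\big)_{j,i}$ has an inverse of norm at most $2P+1$ on $\ell^\infty$.}
\end{equation}
To see this, extend $V\in\C^P$ to an even function on $\Z/(2P+1)\Z$, choosing $V(0)$ so that its sum is zero. Its discrete Fourier transform at $2j-1$ is $-(2P+1)\sum_if_j(i)^2V(i)$. The numbers $\pm(2j-1)$ cover all nonzero residues, so \eqref{jac} follows by Fourier inversion.

Let $\ms U^0$ be the orthogonal matrix of size $2P-1$ whose entries are $\ms U^0_{2i-1,2j-1}=f_j(i)$, $\ms U^0_{2i,2i}=1$, and zero otherwise.

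\begin{lemma}\label{l:tune}
There are a real sequence $\xi^0$ supported in $[1,d']$, a constant diagonal unitary matrix $\ms D$, and holomorphic maps $\xi\mapsto\hat\xi$ and $\xi\mapsto\ms U$ on $\mc B(\xi^0,\rho^3\tau^4)$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\hat\xi_n=\xi_n$ off the chain, and $|\hat\xi-\xi^c|+|\xi-\xi^c|\le\rho^2$;
\item $\ms U^{-1}\ms B(\hat\xi)\ms U=\diag V(\xi)$ and $\ms U=\ms D\ms U^0+\wt O(\tau)$;
\item $|V_i(\xi)-V_j(\xi)|\gtrapprox\tau^2$ for $i\ne j$.
\end{enumerate}
For real $\xi$, the sequence $\hat\xi$ is real and $\ms U$ is unitary.
\end{lemma}

\begin{proof}
First freeze the off-diagonal entries of $\ms B$ at $\hat\xi=\xi^c$. After conjugation by a diagonal unitary matrix $\ms D$, they are positive numbers, which we still denote by $c_i$. Listing the odd sites first, we consider the symmetric matrix
\[
\ms B^0=\begin{pmatrix}V^0_{\rm o}&\ms C\\ \ms C^T&V^0_{\rm e}\end{pmatrix},
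\]
whose diagonal $V^0$ is to be chosen. Choose successively
\[
V^0_{2i}\in\tau^{-2}c_{2i-1}c_{2i}+[0,2P\tau^{-1}]
\]
at mutual distances at least $\tau^{-1}$. The matrix $\ms C(V^0_{\rm e})^{-1}\ms C^T$ is tridiagonal and of size $\wt O(\tau^2)$. Its entries next to the diagonal are $\tau^2+\wt O(\tau^3)$. So we can choose the diagonal matrix $V_{\rm o}^0=\wt O(\tau^2)$ such that
\[
V_{\rm o}^0-\ms C(V^0_{\rm e})^{-1}\ms C^T=\tau^2\ms J+\wt O(\tau^3).
\]

The vector $(f_j,-(V^0_{\rm e})^{-1}\ms C^Tf_j)$ is then an approximate eigenvector of $\ms B^0$ with error $\wt O(\tau^3)$, for the $j$-th eigenvalue of $\tau^2\ms J$. The basis vector at site $2i$ is an approximate eigenvector with error $\wt O(1)$, for the value $V^0_{2i}$. We obtain $2P-1$ disjoint intervals, each of which contains an eigenvalue. By the spectral theorem, the eigenvalues $E^0_j$ of $\ms B^0$ are separated by $\gtrapprox\tau^2$, and the matrix of eigenvectors is $\ms U^0+\wt O(\tau)$.

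Now describe $\hat\xi$ by $V=V(\hat\xi)$ and by its coordinates off the chain. Let $|V-V^0|<\tau^3$, and let those coordinates be within $\rho^3$ of the coordinates of $\xi^c$. Then $\hat\xi-\xi^c=\wt O(\rho^3\tau^{-2})$. By Cauchy's estimate, $\ms D^{-1}\ms B\ms D=\ms B^0+\wt O(\tau^3)$, and the derivatives of the off-diagonal entries with respect to $V$ are $\wt O(\rho^3)$.

The eigenvalues $E_j$ of $\ms B$ and its Riesz projections $\Pi_j$ are therefore holomorphic. If $\ms f_j$ is the $j$-th unit eigenvector of $\ms D\ms B^0\ms D^{-1}$, we take $(\ms f_j^*\Pi_j\ms f_j)^{-1/2}\Pi_j\ms f_j$ as the $j$-th column of $\ms U$. Then $\ms U=\ms D\ms U^0+\wt O(\tau)$, and $\ms U$ is unitary for real parameters. First-order perturbation theory gives
\[
\frac{\partial E_j}{\partial V_i}=(\ms U^{-1})_{ji}\ms U_{ij}+\wt O(\rho^3)=(\ms U^0_{ij})^2+\wt O(\tau).
\]
We also have $|E-E^0|\le\rho^2$ at $V=V^0$. By \eqref{jac} and the contraction principle, $V\mapsto E$ has a holomorphic right inverse on a ball of radius $\gtrapprox\tau^3$ about $E^0$.

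Let $\xi^0$ agree with $\xi^c$ off the chain and satisfy $V(\xi^0)=E^0$. On $\mc B(\xi^0,\rho^3\tau^4)$ we have
\begin{equation}\label{Vvar}
V(\xi)=E^0+\wt O(\tau^4).
\end{equation}
So we may define $\hat\xi$ by requiring that $\hat\xi=\xi$ off the chain and $E=V(\xi)$.
\end{proof}

\subsection{The new tower}

We now pass to action-angle variables for all modes up to $d'$. For $(\theta,y,z,\bar z)\in E_{d'}$, set $\ms a_{2j-1}=f_j(1)$, $\ms a_{2j}=\tau$, and
\begin{gather*}
\varphi_j=\theta_{n_j}-\ell_j\cdot\theta,\qquad\ms w_j,\bar{\ms w}_j=(\ms a_j^2+y_{n_j})^{1/2}e^{\pm i\varphi_j},\\
\ms x=\ms U\ms w,\qquad\bar{\ms x}=(\ms U^{-1})^T\bar{\ms w},\qquad Y_m=y_m+\sum_j\ell_{j,m}(\ms w_j\bar{\ms w}_j-\ms x_j\bar{\ms x}_j).
\end{gather*}
Define a map $\Theta$ into $E_d$, with components $(\tilde\theta,\tilde y,\tilde z,\tilde{\bar z})$, by $\tilde\theta=\theta_{\le d}$, $\tilde y=\eta^2y_{\le d}$, and
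\[
\tilde z_n=\begin{cases}(\rho^2+\eta^2Y_n)^{1/2}e^{i\theta_n}&\text{if }n\in\mc M,\\
\eta\,e^{i\ell_j\cdot\theta}\,\ms x_j&\text{if }n=n_j,\\
\eta\,(\tau^2+y_n)^{1/2}e^{i\theta_n}&\text{for the other }n\in(d,d'],\\
\eta\,z_n&\text{if }n>d'.\end{cases}
\]
The formulas for $\tilde{\bar z}_n$ have the opposite phases, with $\bar{\ms x}_j$ and $\bar z_n$ in place of $\ms x_j$ and $z_n$.

Rotating a conjugate pair by the angle $\ell\cdot\theta$ is symplectic, provided that $\ell_m$ times its action is subtracted from the variable conjugate to $\theta_m$. The map $\Theta$ is composed of such rotations, polar coordinates, the linear symplectic map $\ms w\mapsto\ms x$, and a dilation. Hence $\Theta^*\Omega_d=\eta^2\Omega_{d'}$. By Lemma~\ref{l:chain}(i), $\Theta$ commutes with translations.

\begin{lemma}\label{l:small}
The map $\wt\Psi\circ\Theta$ is a chart of dimension $d'$ and factor $\mu\eta$ on $\mc D(1/d',\tau^3)\times\mc B(\xi^0,\rho^3\tau^4)$. Its Hamiltonian satisfies $\|F'\|_p\lessapprox\eta^2\tau^{-2}$.
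\end{lemma}

\begin{proof}
The actions at the point $\Theta(w)$ have the form $I^0+\eta^2J$. The term of $Z_4(I^0+\eta^2J)$ that is linear in $J$ turns the quadratic part of the Hamiltonian into $N_{\hat\xi}$. In each $M_i$, we replace the square roots $(\rho^2+\eta^2Y_m)^{1/2}$ by $\rho$. Let $\hat\omega_n=n^2+\hat\xi_n$. By Lemma~\ref{l:chain}(i),
\[
\hat\omega_{n_j}-\ell_j\cdot\hat\omega=n_1^2+\xi^c_{n_1}+\rho^3V_j(\hat\xi).
\]
After division by $\eta^2$, the terms just described therefore add up to
\[
\sum_{\substack{n\le d'\\ \text{off the chain}}}\hat\omega_ny_n+\sum_{n>d'}\hat\omega_nz_n\bar z_n+\sum_j(\ell_j\cdot\hat\omega)\ms w_j\bar{\ms w}_j+(n_1^2+\xi_{n_1}^c)\,\bar{\ms x}\cdot\ms x+\rho^3\,\bar{\ms x}\cdot\ms B\ms x .
\]
By Lemma~\ref{l:tune}, this is $N_\xi$ up to a constant. Thus $\eta^2F'$ is the sum of the following terms, listed with their sizes:
\begin{center}
\begin{tabular}{ll}
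the quadratic term $\eta^4Z_4(J)$ & $\wt O(\eta^4)$\\
the errors from the square roots in $M_i$, $\bar M_i$ & $\wt O(\rho\eta^4)$\\
$Z_5'$ & $\wt O(\rho^2\eta^3)$\\
$Z_6'$, and the cubic form minus its value at $I^0$ & $\wt O(\rho^4\eta^2)$\\
$Q$ and $\mc E$ & $\wt O(\rho^7)$.
\end{tabular}
\end{center}
The same bounds hold for the $\h^1$ norms of their gradients with respect to the new variables $z,\bar z$. As $\eta=\rho^{1.55}$, all of these are $\wt O(\eta^4)$. So $F'$ and its gradient in $(z,\bar z)$ are $\wt O(\eta^2)$.

It remains to sum the harmonics. The map $\Theta$ depends on the new angles only through the $\theta_n$ off the chain, the $\ell_j\cdot\theta$, and the $\varphi_j$. Denote this list of at most $2d'$ angles by $\psi$. Each of them has the form $k\cdot\theta$ with $|k|_1\le4d'$ and $|k\cdot\kappa|\le d'$. Hence on $\mc D(1/d',\tau^3)$ we have $|\Im\psi|\le2$ and $|\Im\theta_{\le d}|=o(1)$.

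Now regard the entries of $\psi$ as independent variables in each term of the table. The bounds above hold, and $\Theta$ takes values in $\wt{\mc D}$, on the larger set
\[
|\Im\theta_{\le d}|<r/4,\qquad|\Im\psi|<\alpha\log(1/\rho),\qquad|y|<\tau^2/2,\qquad\|z\|,\|\bar z\|<1,
\]
because each phase factor is at most $\rho^{-\alpha}$ there. The coefficient of $e^{i(k\cdot\theta_{\le d}+k'\cdot\psi)}$ is therefore $\lessapprox\eta^2e^{-r|k|_1/4}\rho^{\alpha|k'|_1}$.

Substitute back the values of $\psi$, and use Cauchy's estimate in $y$. Each such term becomes a single harmonic in $\theta$, whose vector field on $\mc D(1/d',\tau^3)$ is
\[
\lessapprox\eta^2\tau^{-2}e^{-r|k|_1/8}(e^3\rho^\alpha)^{|k'|_1}.
\]
Several terms may give the same harmonic, but $\|\cdot\|_p^p$ is subadditive. The sum of the $p$-th powers over $k$ contributes a constant. The sum over $k'$ contributes at most $(1+O(\rho^{\alpha p}))^{2d'}$, which is bounded by \eqref{dprime}.
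\end{proof}

We apply Proposition~\ref{p:KAM} to $F'$ with
\[
a=1/d',\qquad r=\tau^3,\qquad\delta_0=\rho^3\tau^4,\qquad\eps_0=\rho^{1/200}.
\]
Its hypotheses hold because $\|F'\|_p/\delta_0\lessapprox\rho^{0.1}\tau^{-6}$, while $\eps_0^{14}=\rho^{0.07}$ and $\tau^3\ge\rho^{1/40000}$. We obtain a sequence of charts
\[
\Psi'=\wt\Psi\circ\Theta\circ\Gamma'=\Psi\circ\Gamma\circ\Theta\circ\Gamma',\qquad|\Gamma'-\id|+\|\dd\Gamma'-\id\|\le\rho^{1/25}.
\]
After discarding finitely many of them, they satisfy (T1) and (T2). All estimates below are uniform along this sequence.

\begin{proof}[Proof of Proposition~\ref{p:step}]
We first check (T3). Take real parameters, $n\ge(d')^2$, and $\theta\in\R^{d'}+i[-a/2,a/2]\kappa$. As in Lemma~\ref{l:first}, the $(\theta,y)$ components of $\dd\Gamma'(\theta,0)[\be_n]$ are at most $e^{-na/2}$, which is negligible. So
\[
\dd(\Theta\circ\Gamma')(\theta,0)[\be_n]=\eta\big(\be_n+O(\rho^{1/25})\big).
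\]
The point $\Gamma\circ\Theta\circ\Gamma'(\theta,0)$ is within $O(\rho^{\alpha/2})$ of $(\theta_{\le d},0)$. By Proposition~\ref{p:NF}(b),
\[
\big\|\eta^{-1}\dd\Psi'(\theta,0)[\be_n]-\dd\Psi(\theta_{\le d},0)[\be_n]\big\|_{\mc X}\lesssim\rho^{\alpha/2},
\]
where $\Psi$ is taken at the corresponding real parameter. For real $\theta$, \eqref{loc2} now gives $|g_n'(\theta)-g_n(\theta_{\le d})|\lesssim(d')^2\rho^{\alpha/2}=o(1)$. The inequality in (T3) is strict, so the new charts form a tower.

Let $(U',\omega',b')$ be one of its members. By Proposition~\ref{p:NF}, Lemma~\ref{l:tune}(i), and Cauchy's estimate for $b$ on $\mc B(\xi^*,\delta)$, the first two terms in \eqref{close} tend to zero.

For real $\theta$, let $(\tilde\theta,\tilde y,\tilde z,\tilde{\bar z})=\Theta\circ\Gamma'(\theta,0)$. Taylor expansion in $(\tilde z,\tilde{\bar z})$ gives
\begin{equation}\label{expand}
U'(\theta)=\wt\Psi(\tilde\theta,\tilde y,0,0)+S(\tilde z,\tilde{\bar z})+\mc N,\qquad S=\partial_{(z,\bar z)}\wt\Psi(\tilde\theta,\tilde y,0,0).
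\end{equation}
We estimate the three terms with Lemma~\ref{l:loc}.

By Proposition~\ref{p:NF}(b), the first term differs from $U(\theta_{\le d})$ by $o(1)$ in $\mc X$. This remains true after complex translations in a strip that does not depend on $\nu$. The difference is therefore $o(1)$ in $H^s$.

The operator $S$ has a left inverse, given by the $(z,\bar z)$ components of $(\dd\wt\Psi)^{-1}$. Both operators are $\wt O(1)$ after translations in the same strip. Hence
\begin{equation}\label{twosided}
\|\tilde z\|_{\h^{s+1/2}}\lessapprox\|S(\tilde z,\tilde{\bar z})\|_{H^s}\lessapprox\|\tilde z\|_{\h^{s+1/2}}.
\end{equation}

After translations with $|\Im x|<1/d'$, the second term of \eqref{expand} is $\wt O(\rho)$ in $\mc X$, and $\mc N$ is $\wt O(\rho^2)$. So both are $o(1)$ in $H^3$, which settles the third term in \eqref{close}. Recall that $R^{8s}$ is comparable to $\eta^{-1}\tau^{-1/2}$. Thus we also have
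\begin{equation}\label{Nsmall}
\|\mc N\|_{H^s}\lessapprox\rho^2R^{8s}\le\rho^{0.4}.
\end{equation}

It remains to describe $\tilde z$. Put
\[
\mc A_i(\theta)=\sum_{j=1}^Pf_j(i)f_j(1)\exp\big(\sqrt{-1}\,\varphi_{2j-1}\big),\qquad1\le i\le P .
\]
By Lemma~\ref{l:tune}(ii) and the bound on $\Gamma'-\id$,
\[
|\tilde z_{n_{2i-1}}|=\eta\big(|\mc A_i(\theta)|+\wt O(\tau)\big).
\]
The pumps are $\wt O(\rho)$, and the other coordinates with $n\le d'$ are $\wt O(\eta\tau)$. The part of $\tilde z$ with $n>d'$ has norm at most $\eta\tau$ after translations with $|\Im x|<1/d'$, so Lemma~\ref{l:loc} applies to it. Since $\rho R^{5s}\le\rho^{0.03}$ and $\eta\tau R^{8s}\le\tau^{1/2}$, we find
\begin{equation}\label{znorm}
\|\tilde z\|_{\h^{s+1/2}}=\eta\Big(\sum_{i=1}^Pn_{2i-1}^{2s+1}|\mc A_i(\theta)|^2\Big)^{1/2}+\wt O(\tau^{1/2}).
\end{equation}

At $\theta=0$, orthogonality gives $\mc A_1=1$ and $\mc A_i=0$ for $i\geq2$. The main term in \eqref{znorm} is then $\lessapprox\eta R^{6s}\le\rho^{0.3}$. Together with \eqref{expand}--\eqref{Nsmall}, this completes the proof of \eqref{close}.

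Finally, let $\theta=\omega't$, and let $\xi\in\mc B(\xi^0,\rho^3\tau^4)$ be the center that defines $\omega'$. Then
\[
\varphi_j=\big(n_1^2+\xi_{n_1}^c+\rho^3V_j(\xi)\big)t .
\]
Let $T=\rho^{-3}\tau^{-3}$, and first replace $\xi$ by $\xi^0$. By Lemma~\ref{l:tune}(iii), the average of $|\mc A_P|^2$ over $t\in[T,2T]$ is
\[
\sum_jf_j(P)^2f_j(1)^2+\wt O(\tau)\gtrsim P^{-3}.
\]
Choose $t'\in[T,2T]$ with $|\mc A_P|\gtrapprox1$. By \eqref{Vvar}, restoring $\xi$ changes the phases by only $\wt O(\tau)$, so the same $t'$ works for every member. Since $n_{2P-1}\ge R^8$, estimates \eqref{expand}--\eqref{znorm} give
\[
\|U'(\omega't')\|_{H^s}\gtrapprox\eta R^{8s}\gtrsim\tau^{-1/2}.
\]
By the choice of $\alpha$, this norm is $\gtrsim\tau^{-0.4}$. On the other hand, $(t')^\vartheta\le\rho^{-3.1\vartheta}=\tau^{-0.31}$. This proves \eqref{large}.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

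We recall two standard facts from the energy method; see \cite{ABFS} for the local theory. A skew-adjoint multiplier does not affect the energy estimates. So for $s>\frac32$, a solution in $H^s$ can be continued as long as $\|\partial_xu\|_{L^\infty}$ stays bounded. Also, if $u$ and $\tilde u$ are $H^2$ solutions for the real sequences $b$ and $\tilde b$, then
\begin{equation}\label{stab}
\tfrac{\dd}{\dd t}\|\tilde u-u\|_{L^2}\le\|\partial_xu\|_{L^\infty}\|\tilde u-u\|_{L^2}+\|A_{\tilde b-b}u\|_{L^2}.
\end{equation}
In particular, such solutions are unique.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first show that for small $h>0$ there are a real sequence $b$ and a solution $u$, almost periodic in $H^3_0$, that satisfy \eqref{growth} and
\begin{equation}\label{core}
\sup_n|b_n-2h^2|\le2h^{9/4},\qquad\|u(0)\|_{H^s}\lesssim_sh .
\end{equation}

We construct towers $\mc T_q$ of dimensions $d_q$, and times $t_q\ge q$, such that every member of $\mc T_q$ satisfies $\|U(\omega t_q)\|_{H^s}\ge2q\,t_q^\vartheta$. Let $\mc T_0$ be the tower of Lemma~\ref{l:first}, with $t_0=1$.

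Suppose that $\mc T_q$ is given. Its members are bounded in $H^{s+1}$. So there is $N_q\geq1$ such that, for every member, the projection of $U(\omega t_q)$ to the frequencies $|n|\le N_q$ has $H^s$ norm at least $q\,t_q^\vartheta$. Let $C_q$ be a common Lipschitz constant of the members as maps into $H^3$. Choose $\iota_q>0$ such that
\[
\iota_q\le h^3,\qquad\iota_q\le\tfrac12\iota_{q-1}\ \text{ if }q\geq1,\qquad2\iota_qN_q^s(1+C_qt_q)\le1 .
\]
Apply Proposition~\ref{p:step} to a late member $(U^q,\omega^q,b^q)$ of $\mc T_q$. We obtain $\mc T_{q+1}$ and $t_{q+1}$ as required, with the expression in \eqref{close} at most $\iota_q$. We may also assume that $U^q(\omega^qt)$ solves \eqref{PBO} for $A=A_{b^q}$ up to an error at most $\iota_q$ in $\mc X$.

Regard the $U^q$ as functions on the compact group $\T^{\N}$. They converge uniformly in $H^3$ to a continuous map $U$, and $U^q(0)\to U(0)$ in $H^s$. Moreover $b^q\to b$ in $\ell^\infty$, and each frequency $\omega^q_n$ has a limit $\omega_n$. The function $u(t)=U(\omega t)$ is almost periodic in $H^3_0$, and
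\begin{equation}\label{limit}
\|u(t)-U^q(\omega^qt)\|_{H^3}\le2\iota_q(1+C_q|t|).
\end{equation}
The right-hand side tends to zero locally uniformly in $t$. Hence $u$ solves \eqref{PBO} with $A=A_b$. Since $u(0)\in H^s_0$ and $u$ is bounded in $H^3$, we have $u\in\mc C(\R;H^s_0)$. The bounds \eqref{core} follow from Lemma~\ref{l:first} and $\sum\iota_q\le2h^3$. Finally, \eqref{limit} and the choice of $N_q$ give
\[
\|u(t_q)\|_{H^s}\ge q\,t_q^\vartheta-1,
\]
which proves \eqref{growth}.

Now let $b^0$ be as in the theorem, and let $k\ge1$ be an integer. Define
\[
b'_{kn}=k^2b_n\quad(n\geq1),\qquad b'_m=b^0_m\quad(k\nmid m).
\]
The function $ku(k^2t,kx)$ has Fourier support in $k\Z$ and solves \eqref{PBO} with $A=A_{b'}$. It is almost periodic in $H^3_0$ and satisfies \eqref{growth}.

If $b_\infty>0$, choose $h$ so that $2h^2k^2=b_\infty$. Then
\[
\|b'-b^0\|_{\ell^\infty}\le b_\infty h^{1/4}+\sup_{m\ge k}|b^0_m-b_\infty|,
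\]
which is less than $\eps$ for large $k$. If $b_\infty=0$, fix $k$ with $\sup_{m\ge k}|b_m^0|<\eps/2$, and then take $h$ small. By \eqref{core}, both $\|b'-b^0\|_{\ell^\infty}$ and the $H^s$ norm of the initial data are then less than $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
By approximation, it suffices to consider smooth solutions. Let $\Pi$ be the Szeg\H{o} projector, let $D=-i\partial_x$, and let $\mc L_uf=Df-\Pi(uf)$ be the Lax operator. The flow of \eqref{BO} conserves $\langle\Pi u,(\mc L_u+\kappa)^{-1}\Pi u\rangle$ for all large $\kappa>0$ \cite{KLV}. It therefore conserves the spectral measure of $\Pi u$, and in particular $E(u)=\|\mc L_u^s\Pi u\|_{L^2}^2$.

Write $\mc L_u^s\Pi u=D^s\Pi u+\mc R(u)$. Here $\mc R$ is a sum of nested products, involving $\Pi$, of $j$ factors that carry $s+1-j$ derivatives in total, with $2\le j\le s+1$. We put each factor in $L^{2j}$, and use the Sobolev embedding and interpolation with the conserved $L^2$ norm. Such a term is then $O(\|u\|_{H^s}^{1-(j-1)/(2s)})$ in $L^2$. The same is true if one factor $u$ is replaced by $Au$. With $X=1+\|u\|_{H^s}$, we get
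\[
\|\mc R(u)\|_{L^2}+\|\dd\mc R(u)[Au]\|_{L^2}\lesssim X^{1-\frac1{2s}}.
\]
It follows that $1+E$ is comparable to $X^2$. Since $A$ is skew-adjoint and commutes with $D^s\Pi$, the leading term in $\frac{\dd}{\dd t}E=\dd E(u)[Au]$ vanishes. Hence $|\frac{\dd}{\dd t}E|\lesssim(1+E)^{1-\frac1{4s}}$. Integrating gives the stated bound, and global existence follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:generic}]
Let $\mc O_j$ be the set of $b\in c_0$ for which some smooth solution of mean zero satisfies $\|u(0)\|_{H^s}<1/j$ and $\|u(t)\|_{H^s}>j$ at some time $t>0$. The $H^s$ norm is lower semicontinuous on $L^2$, so \eqref{stab} shows that $\mc O_j$ is open.

Let $b^0\in c_0$ and $0<\eps<1/j$. Take $b$ and $u$ from Theorem~\ref{t:main}, and choose $t>0$ with $\|u(t)\|_{H^s}>j$. Replace $b_n$ by $b^0_n$ for $n>N$, and truncate $u(0)$ to the frequencies $|n|\le N$. By \eqref{stab}, the resulting smooth solutions converge to $u$ in $\mc C([0,t];L^2)$ as $N\to\infty$. For large $N$, the modified sequence therefore lies in $\mc O_j$, and it is within $\eps$ of $b^0$. Thus each $\mc O_j$ is dense, and Baire's theorem applies to $\bigcap_j\mc O_j$.
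\end{proof}

\end{document}
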